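\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cZ{\mathcal Z}
\def\eps{\epsilon}
\def\Tr{\operatorname{Tr}}
\def\Op{\operatorname{Op}}
\def\CT{\operatorname{CT}}

\begin{document}

\title[The algebraic area of lattice walks beyond roots of unity]{The algebraic area of lattice walks and the Hofstadter model beyond roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ouvry, Wagner and Wu showed that the generating function of closed square lattice walks by length and algebraic area is holonomic when the area variable is a root of unity. We prove that at every other value it satisfies no algebraic differential equation. We then fix the area instead. For every symmetric set of steps, the length generating functions for the different nonnegative areas, together with all their derivatives, are algebraically independent over $\C(z)$. In particular, the cogrowth series of the discrete Heisenberg group is not differentially algebraic, and hence not holonomic, for any finite symmetric generating set.
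\end{abstract}

\maketitle

\section{Introduction}

A closed walk on the square lattice winds a whole number of times around each cell, and the sum of these winding numbers is its algebraic area. Let $C_n(A)$ be the number of closed walks of length $n$ that start at the origin and have area $A$. These numbers can be collected in two ways:
$$F(z,Q)=\sum_{n\ge0}Z_n(Q)z^n\quad\text{with}\quad Z_n(Q)=\sum_A C_n(A)Q^A,\qquad\qquad G_A(z)=\sum_{n\ge0}C_n(A)z^n .$$
The first series belongs to quantum mechanics, since $Z_n(e^{i\gamma})$ is the $n$-th moment of the Hofstadter Hamiltonian at flux $\gamma$ \cite{BCBC,Hof}. For rational flux, Ouvry, Wagner and Wu \cite{OWW} proved that
\begin{equation}\label{oww}
F(z,e^{2\pi ip/q})=\Big(1-\frac{zb_{p/q}'(z)}{q\,b_{p/q}(z)}\Big)\frac2\pi K\Big(\frac{16z^{2q}}{b_{p/q}(z)^2}\Big),
\end{equation}
where $b_{p/q}$ is a polynomial and $K$ is the complete elliptic integral. This series is therefore \emph{holonomic}: it satisfies a linear differential equation with polynomial coefficients. A series is called \emph{differentially algebraic} if it satisfies any nontrivial polynomial equation in $z$, itself and its derivatives. Our first result is that \eqref{oww} exhausts the cases in which such an equation exists.

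\begin{theorem}\label{flux}
For the square lattice and $Q\in\C\setminus\{0\}$, the series $F(z,Q)$ is differentially algebraic if and only if $Q$ is a root of unity.
\end{theorem}

The main result concerns the series $G_A$, and it holds on other lattices too. A \emph{step set} is a finite multiset of pairs $s=(v_s,c_s)\in\Z^2\times\Q$, invariant under $s\mapsto-s$, whose vectors $v_s$ generate $\Z^2$. A walk $s_1\cdots s_n$ has endpoint $\sum v_{s_i}$ and area
\begin{equation}\label{area}
\sum_i c_{s_i}+\frac12\sum_{i<i'}v_{s_i}\wedge v_{s_{i'}},
\end{equation}
where $\wedge$ is the determinant. Straight steps, as on the square or triangular lattice, have $c_s=0$. The areas of closed walks form a group $\delta\Z$, where $1/\delta$ is a positive integer. We define $C_n(A)$, $Z_n$ and $G_A$ as before. Reversing a walk shows that $G_{-A}=G_A$, and this turns out to be the only relation.

\begin{theorem}\label{main}
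For every step set, the series $G_0,G_\delta,G_{2\delta},\ldots$ and all their derivatives are algebraically independent over $\C(z)$. In particular, none of them is differentially algebraic.
\end{theorem}

The discrete Heisenberg group $H_3(\Z)$ consists of the pairs $(v,c)$ with $c\in\Z+v_1v_2/2$, multiplied according to \eqref{area}. Each of its finite symmetric generating multisets is a step set, and $G_0$ is then its \emph{cogrowth series}, which counts the words equal to the identity.

Explicit sums for $C_n(A)$ were found in \cite{OW,OP}, and corrections to L\'evy's area law in \cite{BCBC,MO}. The nature of $G_0$ has been studied mostly in group theory. Cogrowth series of amenable groups of superpolynomial growth are not holonomic \cite{GP,BM}. For groups of polynomial growth, Pak and Soukup \cite{PS} proved an undecidability theorem in very large unitriangular groups. They considered it likely that the series of $H_3(\Z)$ with its standard generators is not holonomic. Bodart \cite{Bod} found a non-holonomic example in an extension of $H_3(\Z)$, with one particular generating multiset, and left $H_3(\Z)$ itself open; see \cite{AER} for a recent account. Theorem~\ref{main} settles this problem for all symmetric generating sets. It also gives a negative answer to the question of Katzarkov, Kontsevich and Stanley, recorded in \cite{PS}, whether cogrowth series of linear groups are always differentially algebraic.

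Section~\ref{s:flux} proves Theorem~\ref{flux} by a growth argument. In Sections~\ref{s:qm} and~\ref{s:asy} we obtain the full singular expansion of $G_A$ by summing over Landau levels, which brings in all even powers of $\pi$. In Section~\ref{s:area} the transcendence of $\pi$ turns it into a free parameter. After an analytic continuation, this parameter becomes an imaginary flux, and the growth argument applies again. Transcendental constants have been used before to rule out algebraic generating functions \cite{Fla,Sto}. The continuation is a version of the passage between quantum periods familiar from mirror symmetry \cite{ACDKV,HKT}. Technical proofs are collected in the appendix.

\section{The generating function at fixed flux}\label{s:flux}

\subsection{Growth of coefficients}

Let $\mathbb K$ be a field of characteristic zero with an absolute value. We call it \emph{admissible} if every nonzero polynomial $p$ over $\mathbb K$ satisfies $|p(n)|\ge n^{-C}$ for some $C$ and all large integers $n$. We need three examples:
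\begin{itemize}
\item subfields of $\C$;
\item number fields with a non-archimedean absolute value, by the product formula;
\item fields whose absolute value is trivial on $\Q$. By Lagrange interpolation, $|p(n)|$ then equals the largest absolute value of a coefficient of $p$, with at most $\deg p$ exceptions.
\end{itemize}
For $y=\sum y_nz^n\in\mathbb K[[z]]$ put
$$\omega(y)=\max\Big(0,\ \limsup_{n\to\infty}\frac{\log|y_n|}{n^2}\Big).$$
For $w\ge0$, the series with $\omega(y)\le w$ form a ring $\mathcal O_w$, which contains $\mathbb K[z]$ and is stable under differentiation.

\begin{lemma}\label{growth}
Let $\mathbb K$ be admissible. If $y\in\mathbb K[[z]]$ satisfies a nontrivial algebraic differential equation with coefficients in $\mathcal O_w$, then $y\in\mathcal O_w$.
\end{lemma}

This is a variant of theorems of Maillet, Mahler, and Sibuya and Sperber \cite{Mah,SS}. The appendix contains a proof by their recursion method.

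\subsection{Walks of nearly maximal area}

Consider a closed square lattice walk of length $4l$, with $2a$ horizontal and $2b$ vertical steps. Let its abscissa $x$ range from $x_-$ to $x_+$, and put $\rho=x_+-x_-\le a$. Its area is $\sum_{\rm up}x-\sum_{\rm down}x$. Writing this as $l^2-k$, we find
\begin{equation}\label{deficit}
k=(a-l)^2+b(a-\rho)+\sum_{\rm up}(x_+-x)+\sum_{\rm down}(x-x_-).
\end{equation}
All terms on the right are nonnegative. We draw two conclusions for large $l$.
\begin{itemize}
\item Suppose that $k<l/2$. Then $a,b>k$ and $\rho=a$. Read cyclically, the horizontal steps are $a$ steps right followed by $a$ steps left. They leave one gap at each extreme abscissa and two gaps at each other abscissa. No gap contains both an up and a down step, since this would cost $a$ in \eqref{deficit}. Distributing the vertical steps among the gaps and choosing a starting point gives
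\begin{equation}\label{top}
C_{4l}(l^2-k)=4l\,[t^k]\Theta(t),\qquad \Theta(t)=\sum_{j\in\Z}t^{j^2}\prod_{i\ge1}(1-t^i)^{-4}.
\end{equation}
\item For fixed $B$, only $e^{o(l)}$ walks have $k\le Bl$. Indeed, $a-\rho=O(1)$ for these walks, so the horizontal steps change direction $O(1)$ times. At most $B\sqrt l$ vertical steps cost more than $\sqrt l$ each. The others lie in $O(\sqrt l)$ gaps near the two extremes, and within each such gap they have the same direction. Hence the walk consists of $O(\sqrt l)$ runs of equal steps.
\end{itemize}

We can now prove Theorem~\ref{flux}. Roots of unity are covered by \eqref{oww}. For any other $Q$, the field $\mathbb K=\Q(Q)$ has an admissible absolute value with $|Q|\ne1$. For algebraic $Q$ this is Kronecker's theorem, and for transcendental $Q$ we use the degree in $Q$. Since $Z_n(Q)=Z_n(1/Q)$, we may assume $|Q|>1$.

The terms with $k\ge l/2$ make an exponentially small contribution to
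$$Q^{-l^2}Z_{4l}(Q)=\sum_{k\ge0}C_{4l}(l^2-k)Q^{-k}.$$
In the non-archimedean case this is clear. In the archimedean case they contribute at most $e^{o(l)}|Q|^{-l/2}+4^{4l}|Q|^{-Bl}$, and we take $B$ large. By \eqref{top}, the quotient $Z_{4l}(Q)/(4lQ^{l^2})$ tends to $\Theta(1/Q)$ in the completion of $\mathbb K$. This limit is nonzero, by Jacobi's triple product in the archimedean case and because $\Theta\in1+t\Z[[t]]$ otherwise. Thus $\omega(F(z,Q))\ge\frac1{16}\log|Q|>0$.

A differential equation over $\C[z]$ would give one over $\mathbb K[z]$ by linear algebra, and this contradicts Lemma~\ref{growth} with $w=0$.\qed

\section{Hofstadter quantum mechanics at small flux}\label{s:qm}

From now on we fix a step set with $m$ elements and write
$$h(X)=\sum_sX^{v_s},\qquad d_0(\theta)=m-h(e^{i\theta})=\sum_s(1-\cos v_s\cdot\theta)\qquad(\theta\in\R^2).$$
The function $d_0$ vanishes exactly on $2\pi\Z^2$, where it has nondegenerate minima. The letter $\eps_0$ denotes a sufficiently small positive constant, and $O(\gamma^\infty)$ means $O(\gamma^M)$ for every $M$.

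\subsection{The spectral measure}

The hopping operators $T_s|w\rangle=e^{i\gamma(c_s+w\wedge v_s/2)}|w+v_s\rangle$ are unitary on $\ell^2(\Z^2)$, and $H_\gamma=\sum_sT_s$ is self-adjoint. Let $\nu_\gamma$ be the spectral measure of $m-H_\gamma$ at $|0\rangle$. It is a probability measure with
\begin{equation}\label{gap}
\int(m-\eps)^n\,d\nu_\gamma(\eps)=Z_n(e^{i\gamma}),\qquad \operatorname{supp}\nu_\gamma\subset[c\gamma,2m]\quad(0\le\gamma\le\pi/\delta)
\end{equation}
for some $c>0$. Here $Z_n(e^{i\gamma})$ stands for $\sum_AC_n(A)e^{i\gamma A}$.

To see the lower bound on the support, take a unit vector $\psi$ and put
$$\mathcal E=\langle\psi,(m-H_\gamma)\psi\rangle=\tfrac12\sum_s\|(1-T_s)\psi\|^2.$$
Any fixed product $T$ of hopping operators satisfies $\|(1-T)\psi\|\le C\sqrt{\mathcal E}$. A closed walk of area $\delta$ thus gives $|1-e^{i\gamma\delta}|^2\le C\mathcal E$. Products $T_x,T_y$ with displacements $(1,0),(0,1)$ satisfy $[1-T_x,1-T_y]=(1-e^{\pm i\gamma})T_xT_y$. Taking expectations, we get $|1-e^{i\gamma}|(1-C\sqrt{\mathcal E})\le C\mathcal E$. The two inequalities imply $\mathcal E\ge c\gamma$.

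\subsection{Moments of the area}

Expand the $j$-th power of \eqref{area}, and group the terms by the set of positions that they involve. This gives
\begin{equation}\label{moments}
\sum_{\text{walks of length }n}(\text{area})^jX^{\text{endpoint}}=\sum_{r=0}^{2j}\binom nr P_{j,r}(X)h(X)^{n-r},
\end{equation}
where $P_{j,r}$ does not depend on $n$ and is a rational linear combination of monomials $X^{v_{s_1}+\dots+v_{s_r}}$.

For a Laurent polynomial $P=\sum p_vX^v$ with rational coefficients and $0\le\eps<\eps_0$, let $V_P(\eps)$ be the integral of $P(e^{i\theta})$ over $\{\theta\in[-\pi,\pi]^2:d_0(\theta)\le\eps\}$. For a unit vector $\alpha$, the function $d_0(\sqrt\varrho\,\alpha)$ is entire in $\varrho$. It has positive derivative for $\varrho\le0$ and tends to $-\infty$ as $\varrho\to-\infty$. So it has an inverse $\varrho(\eps,\alpha)$ that is analytic for $\eps<\eps_0$, and polar coordinates give
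$$V_P(\eps)=\frac12\int_{|\alpha|=1}\int_0^{\varrho(\eps,\alpha)}\sum_vp_v\cos(\sqrt\varrho\;v\cdot\alpha)\,d\varrho\,d\alpha .$$
This formula continues $V_P$ analytically to $(-\infty,\eps_0)$. It also shows that for $E>m$,
\begin{equation}\label{VW}
V_P(m-E)=-W_P(E),\qquad W_P(E)=\int_{\{x\in\R^2:\ h(e^x)\le E\}}P(e^x)\,dx .
\end{equation}

The Taylor coefficients of $V_P/\pi$ at $0$ are algebraic numbers. Indeed, a linear change of $\theta$ with algebraic entries makes the quadratic part of $d_0$ equal to $|\theta|^2$. The coefficients are then averages over the circle of polynomials with algebraic coefficients. We define
\begin{equation}\label{S}
S(\eps,\gamma)=\sum_{j\ge0}S_j(\eps)\gamma^j,\qquad S_j=\frac{i^j}{\pi\,j!}\sum_{r=0}^{2j}\frac1{r!}V^{(r)}_{P_{j,r}} .
\end{equation}
This is a formal series in $\gamma$. Its coefficients are analytic on $(-\infty,\eps_0)$, they have algebraic Taylor coefficients at $0$, and $S_0(0)=0$.

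\subsection{Landau levels}

We show that $S$ governs the bottom of the spectrum, along the lines of the semiclassical analysis of Harper's equation \cite{HS,RB}. Let $\Op$ be the Weyl quantisation on $L^2(\R)$ with Planck constant $\gamma>0$. Let $a\sim a_0+\gamma a_1+\cdots$ be a real symbol on $\R^2$, bounded with all its derivatives. Besides the composition and trace formulas, we use two standard results.
\begin{itemize}
\item \emph{Functional calculus} \cite[Chapter 8]{DS}. For $\phi\in C_c^\infty(\R)$, the operator $\phi(\Op(a))$ has a symbol in the same class, with expansion $\sum_j\gamma^j\sum_{r\le2j}p_{j,r}\,\phi^{(r)}(a_0)$. The $p_{j,r}$ are universal polynomials in the $a_i$ and their derivatives.
\item \emph{Birkhoff normal form} (the one-dimensional case of \cite[Sections 2--4]{CV}; see also \cite{HR,Sj}). Suppose that $a_0$ has a nondegenerate minimum $a_0(0)=0$, that $a_0$ is bounded below by a positive constant outside each neighbourhood of $0$, and that $a_1(0)=0$. Then there are $I_0>0$ and a smooth function $f(I,\gamma)$, with $f=\partial_\gamma f=0$ and $\partial_If>0$ at the origin, such that the eigenvalues $\lambda_0\le\lambda_1\le\cdots$ at the bottom of the spectrum of $\Op(a)$ satisfy
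\begin{equation}\label{NF}
\lambda_k=f(I,\gamma)+O(I^\infty),\qquad\text{uniformly for }I=(2k+1)\gamma\le I_0 .
\end{equation}
\end{itemize}

Let $d(\theta)=\sum_s(1-\cos(v_s\cdot\theta-\gamma c_s))$ and $D=\Op(d)$. Then $m-D=\sum_se^{-i\gamma c_s}\Op(e^{iv_s\cdot\theta})$ is a sum of unitary operators that multiply according to \eqref{area}. Choose $\chi\in C_c^\infty((-4,4)^2)$ whose translates by $2\pi\Z^2$ add up to $1$; note that $\chi=1$ on $[-2,2]^2$. The trace of $\Op(e^{iv\cdot\theta})\Op(\chi)$ is $2\pi/\gamma$ for $v=0$, and zero for all other $v\in\Z^2$. Hence
\begin{equation}\label{trace}
\int\phi\,d\nu_\gamma=\frac\gamma{2\pi}\Tr\big(\phi(D)\Op(\chi)\big)
\end{equation}
for polynomials $\phi$, and by approximation for all continuous $\phi$. We proceed in three steps.

\begin{itemize}
\item \emph{Expansion in the flux.} By \eqref{trace} and the functional calculus, $\int\phi\,d\nu_\gamma\sim\sum_j\gamma^j\rho_j(\phi)$ for smooth $\phi$, where the $\rho_j$ are compactly supported distributions. Such distributions are determined by their values on polynomials, so \eqref{moments} gives
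$$\rho_j(\phi)=\frac{i^j}{4\pi^2j!}\sum_r\frac{(-1)^r}{r!}\int_{[-\pi,\pi]^2}P_{j,r}(e^{i\theta})\,\phi^{(r)}(d_0(\theta))\,d\theta .$$
If $\phi\in C_c^\infty(-\eps_0,\eps_0)$ is constant near $0$, integration by parts turns this into
\begin{equation}\label{rho}
\rho_j(\phi)=-\frac1{4\pi}\int_0^{\eps_0}\phi'(\eps)S_j(\eps)\,d\eps .
\end{equation}
Since $Z_n(e^{i\gamma})$ is even in $\gamma$, it follows that $S_j=0$ for odd $j$.

\item \emph{Reduction to one well.} Take a smooth function $0\le\chi_1\le1$ that equals $1$ for $|\theta|\le1$ and $0$ for $|\theta|\ge2$. Put $\tilde D=\Op(\chi_1d+1-\chi_1)$. The normal form applies to $\tilde D$, and $\lambda_k$ and $f$ will refer to this operator. After decreasing $I_0$, both $\lambda_k$ and $f(I,\gamma)$ in \eqref{NF} lie between two positive multiples of $I$.

Let $\phi\in C_c^\infty(-\eps_0,\eps_0)$. Then $\phi(\tilde D)$ has rank $O(1/\gamma)$. The expansion of its symbol is supported in the open unit disc, and it agrees with that of $\phi(D)$ near the support of $\chi$. Therefore
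$$(\phi(D)-\phi(\tilde D))\Op(\chi),\qquad\phi(\tilde D)(1-\Op(\chi)),\qquad(D-\tilde D)\phi(\tilde D)$$
are $O(\gamma^\infty)$ in trace norm. The first has a symbol that is $O(\gamma^\infty)$ in the Schwartz space, and for the other two we combine the operator norm with the rank. Now expand $(1-D/m)^n-(1-\tilde D/m)^n$ as a telescoping sum. The operator $1-D/m$ is a contraction, and so is $1-\tilde D/m$ on the range of $\phi(\tilde D)$. With \eqref{trace} we obtain, uniformly in $n\ge0$,
\begin{equation}\label{onewell}
\int\phi(\eps)\Big(1-\frac\eps m\Big)^nd\nu_\gamma(\eps)=\frac\gamma{2\pi}\sum_k\phi(\lambda_k)\Big(1-\frac{\lambda_k}m\Big)^n+(n+1)\,O(\gamma^\infty).
\end{equation}

\item \emph{The quantisation rule.} Let $\hat S(\cdot,\gamma)$ be the inverse function of $f(\cdot,\gamma)$, and let $\hat S_j(\eps)$ be its Taylor coefficients in $\gamma$. We claim that
\begin{equation}\label{BS}
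\text{the Taylor series of $\hat S$ at the origin is $S$.}
\end{equation}
Fix $J$. By \eqref{onewell} with $n=0$, we have $\frac\gamma{2\pi}\sum_k\phi(\lambda_k)=\sum_{j<J}\gamma^j\rho_j(\phi)+O(\gamma^J)$. For $\phi$ supported in a fixed compact subinterval, the uniform boundedness principle bounds the remainder by $C\gamma^J\|\phi\|_{C^M}$ with $M=M(J)$.

Apply this to $\phi_\eta(\eps)=\phi(\eps/\eta)$, where $\phi=1$ near $0$, $\phi$ is nonincreasing on $[0,\infty)$, and $\eta\to0$. For $\gamma\le\eta^2$, the normal form \eqref{NF} and the Euler--Maclaurin formula give
$$\frac\gamma{2\pi}\sum_k\phi_\eta(\lambda_k)=\frac1{4\pi}\int_0^{I_0}\phi_\eta(f(I,\gamma))\,dI+O(\eta^\infty)=-\frac1{4\pi}\int_0^{\eps_0}\phi_\eta'(\eps)\hat S(\eps,\gamma)\,d\eps+O(\eta^\infty).$$
There are no boundary terms, because $\phi_\eta(f(I,\gamma))$ is constant near both ends. Comparison with \eqref{rho} yields
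$$\sum_{j<J}\gamma^j\int_0^{\eps_0}\phi_\eta'\,(\hat S_j-S_j)\,d\eps=O(\gamma^J\eta^{-M})+O(\eta^\infty).$$
Take $\gamma=\eta^B,2\eta^B,\ldots,J\eta^B$ with $B\ge3$ and solve the Vandermonde system. Each integral is then $O(\eta^{B-M})$. As $B$ is arbitrary and $\phi_\eta'$ has constant sign on $[0,\infty)$, the function $\hat S_j-S_j$ vanishes to infinite order at $0$. This proves \eqref{BS}.
\end{itemize}

\section{Asymptotics}\label{s:asy}

\subsection{The general shape}

For $A\in\delta\Z$, Fourier inversion gives
$$C_n(A)=\int(m-\eps)^nd\mu_A(\eps),\qquad\mu_A=\frac\delta\pi\int_0^{\pi/\delta}\cos(A\gamma)\,\nu_\gamma\,d\gamma .$$
Put
$$u_k=\frac1{2k+1},\qquad U_j=\sum_{k\ge0}u_k^{2j}=(1-4^{-j})\zeta(2j)\in\Q\,\pi^{2j},$$
and for $j\ge1$ define
\begin{equation}\label{beta}
\beta_{A,j}(\eps)=[\gamma^{2j-2}]\,\cos(A\gamma)\,S^{2j-1}\,\partial_\eps S .
\end{equation}
Since $S$ is even in $\gamma$ and $S_0(0)=0$, we have $\beta_{A,j}=O(\eps^j)$.

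\begin{proposition}\label{edge}
Let $\phi\in C_c^\infty(-\eps_0,\eps_0)$ be equal to $1$ near $0$. There is a smooth function $b_A$ with Taylor series $\sum_{j\ge1}U_j\beta_{A,j}(\eps)$ at $0$ such that
\begin{equation}\label{cn}
\int\phi(\eps)\Big(1-\frac\eps m\Big)^nd\mu_A(\eps)=\frac\delta{2\pi^2}\int_0^{\eps_0}\phi(\eps)b_A(\eps)\Big(1-\frac\eps m\Big)^nd\eps+O(n^{-\infty}).
\end{equation}
\end{proposition}

\begin{proof}
In \eqref{onewell} we may replace $\lambda_k$ by $f(I,\gamma)$, where $I=(2k+1)\gamma\le I_0$. This changes each of the $O(1/\gamma)$ terms by $O(nI^Me^{-cnI})=O(n^{1-M})$, for every $M$. The resulting identity has error $O(n^{-\infty})$ for $\gamma\le n^{-1/2}$. For $n^{-1/2}\le\gamma\le\pi/\delta$, both of its sides are $O(e^{-c\sqrt n})$, by \eqref{gap} and $f\ge cI$. So up to $O(n^{-\infty})$, the left side of \eqref{cn} is
$$\frac\delta{2\pi^2}\sum_{k\ge0}\int_0^{u_kI_0}\gamma\cos(A\gamma)\,\phi(f)\Big(1-\frac fm\Big)^nd\gamma,\qquad f=f(\gamma/u_k,\gamma).$$

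For $0\le u\le1$, the equation $f(I,uI)=\eps$ has a solution $I(\eps,u)$ that is smooth for $|\eps|\le\eps_0$. Its Taylor coefficients in $\eps$ are polynomials in $u$, because $\partial_\gamma f(0,0)=0$. Put $\Gamma=uI(\eps,u)$ and $\Phi(\gamma)=\int_0^\gamma x\cos(Ax)\,dx$, and use $\eps$ as the variable in each integral. This gives \eqref{cn} with
$$b_A(\eps)=\sum_{k\ge0}\partial_\eps\Phi(\Gamma(\eps,u_k)).$$
The sum converges with all its derivatives, since $\Phi(\Gamma)$ is $u^2$ times a smooth function.

By \eqref{BS}, the Taylor series of $\Gamma$ satisfies $\Gamma=uS(\eps,\Gamma)$. Lagrange inversion gives $[u^l]\Phi(\Gamma)=\frac1l[\gamma^{l-2}]\cos(A\gamma)S^l$, which vanishes for odd $l$. Differentiating in $\eps$ and summing over $k$ finishes the proof.
\end{proof}

Now let $\mathcal G_A(E)=E^{-1}G_A(1/E)=\int(E-m+\eps)^{-1}d\mu_A(\eps)$ for $E>m$. The measure $(1-\phi)\mu_A$ contributes a function that is analytic at $E=m$. The error term in \eqref{cn} contributes a function that is smooth on $[m,\infty)$. In the remaining integral $\int_0^{\eps_0}\phi(\eps)b_A(\eps)(E-m+\eps)^{-1}d\eps$, we subtract from the numerator its value at $\eps=m-E$. We find that, as $E$ decreases to $m$,
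\begin{equation}\label{sing}
\mathcal G_A(E)=-\frac\delta{2\pi^2}\,b_A(m-E)\log(E-m)+\big(\text{a function smooth up to }E=m\big).
\end{equation}

\subsection{A special case}

For the square lattice, the Taylor coefficients of $S$ are rational. At $X=e^{i\theta}$ we have
$$P_{2,2}=2\cos\theta_1\cos\theta_2,\qquad P_{2,3}=-4(\cos\theta_1\sin^2\theta_2+\cos\theta_2\sin^2\theta_1),$$
and the other $P_{2,r}$ vanish. This gives $S=\eps+(\eps^2+\gamma^2)/16+\cdots$, in agreement with \cite{RB}, and so
$$\beta_{A,j}=\binom{2j-1}{j}\frac{\eps^j}{16^{j-1}}+O(\eps^{j+1}),\qquad b_A=\frac{\pi^2}8\Big(\eps+\frac{12+\pi^2}{64}\eps^2+\cdots\Big).$$
The measure $\mu_A$ is symmetric about $\eps=4$. Hence \eqref{cn} yields a complete expansion for fixed $A$ and even $n\to\infty$:
$$C_n(A)\sim\frac{2\cdot4^n}{n^2}\Big(1-\frac{12-\pi^2}{8n}+\frac{\alpha_2(A)}{n^2}+\frac{\alpha_3(A)}{n^3}+\cdots\Big).$$
Here $\alpha_j(A)$ is a polynomial in $\pi^2$ of degree exactly $j$, with rational coefficients. The first correction agrees with the one that follows from \cite{BCBC}.

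\subsection{Continuation to large energy}

Far outside the spectrum, the moments $Z_n$ reappear in $S$ as coefficients of a logarithm. The following statement is proved in the appendix.

\begin{proposition}\label{infty}
There are an integer $N\ge1$, a constant $\kappa>0$, and even real-analytic functions $\cZ_\sigma:\R\to\R$, indexed by $\sigma\in\frac1N\Z_{\ge0}$, with the following properties.
\begin{enumerate}
\item As $E\to+\infty$, there is an asymptotic expansion
$$S_j'(m-E)\sim\frac{\log E}\pi\sum_\sigma\big([\gamma^j]\cZ_\sigma(i\gamma)\big)E^{-\sigma-1}+\big(\text{a series in }\C((E^{-1/N}))\big),$$
which can be differentiated term by term any number of times.
\item For integers $n\ge0$, we have $\cZ_n(g)=\kappa Z_n(e^g)$.
\item The limit $\Lambda_\sigma=\lim_{g\to+\infty}g^{-1}\log|\cZ_\sigma(g)|$ exists in $[-\infty,\infty)$, and $\Lambda_\sigma\le C(1+\sigma)^2$.
\end{enumerate}
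\end{proposition}

\section{The generating functions at fixed area}\label{s:area}

We now prove Theorem~\ref{main}. Suppose that the series $G_A$ with $A\in\{0,\delta,\ldots,(r-1)\delta\}$ satisfy a nontrivial differential relation over $\C(z)$. They have rational coefficients, so by linear algebra the functions $\mathcal G_A$ satisfy a nontrivial polynomial relation over $\Q[E]$ together with their $E$-derivatives. Let $R\ne0$ be its homogeneous part of highest degree in the unknowns and their derivatives. We construct further solutions of $R=0$, each a tuple indexed by $A$, until we reach a contradiction.

\begin{itemize}
\item \emph{The coefficient of the logarithm.} Insert \eqref{sing} into the relation. The result is a polynomial in $\log(E-m)$ whose coefficients are smooth functions divided by powers of $E-m$. It vanishes identically, so the Laurent expansion of each coefficient vanishes. The highest power of the logarithm shows that $R$ annihilates the tuple of formal series
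$$\sum_{j\ge1}U_j\beta_{A,j}(\eps),\qquad\eps=m-E .$$

\item \emph{Turning $\pi$ into a variable.} Apply $R$ to the tuple
\begin{equation}\label{family}
\sum_{j\ge1}U_jt^j\beta_{A,j}(\eps).
\end{equation}
The $\beta_{A,j}$ have algebraic Taylor coefficients and are $O(\eps^j)$, and $U_j\in\Q\pi^{2j}$. So every coefficient of the result, as a series in $\eps$, is a polynomial in $\pi^2t$ with algebraic coefficients. It vanishes at $t=1$. Since $\pi$ is transcendental, it is the zero polynomial. Thus $R$ annihilates \eqref{family} identically in $t$.

\item \emph{Analytic continuation.} Now read this identity as a formal series in $t$. By \eqref{beta}, each coefficient is a polynomial in $E$ and in finitely many of the $S_j$ and their derivatives. It is analytic for $\eps<\eps_0$, so it vanishes for all $E>m$. We may therefore substitute the expansions of Proposition~\ref{infty}, and obtain identities in $\C((E^{-1/N}))[L]$, where $L=\log E$.

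\item \emph{The leading logarithm.} The coefficients of $\partial_\eps S$ have degree at most one in $L$. Integrating and using $\cZ_0=\kappa$, we see that $S=-\frac\kappa{2\pi}L^2$ plus terms of degree at most one in $L$. Hence $\beta_{A,j}$ has degree at most $4j-1$ in $L$, and its coefficient of $L^{4j-1}$ is
$$-\frac\kappa{2\pi^2}\Big(-\frac{\kappa^2}{4\pi^2}\Big)^{j-1}[g^{2j-2}]\,\cosh(Ag)\sum_\sigma\cZ_\sigma(g)E^{-\sigma-1}.$$
Differentiation does not raise the degree in $L$, and it acts on the top coefficient by differentiation. In the coefficient of $t^l$ in our identity, we extract the coefficient of $L^{4l-\deg R}$. We then put $g^2=-\kappa^2t/4\pi^2$ and remove a common factor, as $R$ is homogeneous. It follows that $R$ annihilates
\begin{equation}\label{y}
y_A=\sum_\sigma E^{-\sigma-1}\sum_{k\ge0}u_k^2\cosh(Au_kg)\,\cZ_\sigma(u_kg),
\end{equation}
at first as a formal series in $g$. The inner sums are real-analytic on $\R$, because $u_k\to0$ and $\sum u_k^2<\infty$. Each power of $E$ in the identity involves finitely many of them. So $R$ annihilates \eqref{y} for every real $g$.

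\item \emph{Large imaginary flux.} Fix a nonprincipal ultrafilter on the positive integers $g$. For a real sequence $a(g)$, let $\|a\|$ be the limit of $|a(g)|^{1/g}$ along it. The sequences with $\|a\|<\infty$, modulo those with $\|a\|=0$, form a field $\mathbb K$; this is Robinson's construction \cite{LR}. On this field, $\|\cdot\|$ is an absolute value that is trivial on $\Q$, so $\mathbb K$ is admissible. We regard \eqref{y} as a solution of $R=0$ in $\mathbb K[[\xi]]$, where $\xi=E^{-1/N}$.

For $0\le l<r$, the function
$$p_l(x)=\prod_{k<l}\big(\cosh(\delta x)-\cosh(\delta u_kg)\big)$$
is a $\mathbb K$-linear combination of $1,\cosh(\delta x),\ldots,\cosh(l\delta x)$, with nonzero last coefficient. So an invertible linear transformation takes the $y_A$ to the series
$$Y_l=\sum_\sigma E^{-\sigma-1}\sum_{k\ge l}u_k^2\,p_l(u_kg)\,\cZ_\sigma(u_kg)\qquad(0\le l<r).$$
Put $e_l=\delta\sum_{k<l}u_k$ and $\Lambda_\sigma^+=\max(\Lambda_\sigma,0)$. The term $k=l$ of the inner sum has norm $\exp(e_l+u_l\Lambda_\sigma)$. For $k>l$ we use $|p_l(u_kg)|\le e^{e_lg}$, together with the bound $|\cZ_\sigma(x)|\le C_{\sigma,\eta}e^{(\Lambda^+_\sigma+\eta)x}$, valid for $x\ge0$ and $\eta>0$. The sum of these terms thus has norm at most $\exp(e_l+u_{l+1}\Lambda^+_\sigma)$. The term $k=l$ dominates whenever $\Lambda_\sigma>0$, and consequently
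$$\omega(Y_l)=\frac{u_l\Lambda}{N^2},\qquad\Lambda=\limsup_{\sigma\to\infty}\frac{\Lambda_\sigma^+}{\sigma^2}.$$

By Proposition~\ref{infty}, $\Lambda$ is finite, and $\Lambda_n$ is the largest area of a closed walk of length $n$. The commutator of the $b$-th powers of two walks with endpoints $(1,0)$ and $(0,1)$ has length $O(b)$ and area $b^2$, so $\Lambda>0$. Therefore
$$\omega(Y_0)>\omega(Y_1)>\cdots>\omega(Y_{r-1})>0 .$$
\end{itemize}

By Lemma~\ref{growth}, $Y_l$ satisfies no algebraic differential equation over the ring generated by $\mathbb K[\xi]$ and by $Y_{l+1},\ldots,Y_{r-1}$ with their derivatives. By descending induction on $l$, the $Y_l$ and their derivatives are algebraically independent over $\mathbb K(\xi)$. The same then holds for the $y_A$, whether we differentiate in $\xi$ or in $E$. This contradicts $R\ne0$, and Theorem~\ref{main} is proved.\qed

\section{Conclusion}

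On the square lattice, the elliptic formula \eqref{oww} covers every flux at which the moment generating function satisfies an algebraic differential equation. At fixed area there are no differential relations at all, for any symmetric step set.

There is also a consequence for larger groups. \emph{A finitely generated virtually nilpotent group is virtually abelian if and only if all its finitely supported symmetric random walks have differentially algebraic return generating functions.} For a virtually abelian group, these functions are constant terms of rational functions, and hence holonomic \cite{Lip}. Any other such group contains $H_3(\Z)$. Give weight $1$ to the standard generators of this subgroup, and a transcendental weight $\tau>0$ to a symmetric generating set of the whole group. A differential equation for the return series could be taken over $\Q[\tau,z]$ and not divisible by $\tau$. Setting $\tau=0$ would then contradict Theorem~\ref{main}.

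This last argument needs a transcendental weight. It does not decide whether the unweighted cogrowth series of the unitriangular groups of size at least $4$ can be holonomic. Non-symmetric step sets are also left open.

\section{Appendix}

\subsection{Proof of Lemma~\ref{growth}}

Write the equation as $R(y,\vartheta y,\ldots,\vartheta^ry)=0$, where $\vartheta=z\,d/dz$ and $R$ has minimal total degree. Then not all the series $R_i=\partial_iR(y,\ldots,\vartheta^ry)$ vanish. Let $e$ be the least of their orders in $z$, and put $p(n)=\sum_in^i[z^e]R_i$, a nonzero polynomial. Let $y_{<n}$ be the truncation of $y$ below degree $n$. For $n>e$, Taylor's formula gives
\begin{equation}\label{rec}
p(n)y_n=-[z^{n+e}]R(y_{<n},\ldots,\vartheta^ry_{<n}).
\end{equation}
Fix $w<w_1<w_2$, and choose $n_*\ge e+2$ such that $|p(n)|\ge n^{-C}$ for $n\ge n_*$. We show by induction that, for a large constant $M\ge1$,
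$$|y_n|\le M^{n-n_*+1}e^{w_2n^2}\qquad(n\ge n_*).$$

The right side of \eqref{rec} has $n^{O(1)}$ terms. Each is a product of an integer of size $n^{O(1)}$, a coefficient of size $O(e^{w_1n_0^2})$, and a bounded number of factors $y_{n_i}$ with $n_i<n$. Here $n_0+n_1+\cdots=n+e$. The factors with $n_i<n_*$ are bounded independently of $M$.

The other factors contribute at most $M^{n-n_*}$. This is clear if there is at most one of them, and otherwise the exponent is at most $n+e-2(n_*-1)\le n-n_*$. Moreover,
$$w_1n_0^2+w_2\sum_{i\ge1}n_i^2\le\max\big(w_2(n-1)^2+w_2(e+1)^2,\ w_1(n+e)^2+w_2e^2\big)\le w_2n^2-cn+C,$$
where the two alternatives correspond to $n_0<n$ and $n_0\ge n$. Hence $|y_n|\le C'M^{n-n_*}e^{w_2n^2}$, with $C'$ independent of $n$ and $M$. Taking $M\ge C'$ closes the induction. Since $w_2>w$ was arbitrary, $\omega(y)\le w$.\qed

\subsection{Proof of Proposition~\ref{infty}: the expansion}

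We use the standard toric method for fibre integrals \cite{AGV}. Subdivide the normal fan of the convex hull of the $v_s$ into cones spanned by bases $(n_1,n_2)$ of $\Z^2$, and call these cones \emph{corners}. At a corner, one vertex $v$ of the hull maximises the scalar products with both $n_1$ and $n_2$. Put $a_i=v\cdot n_i\ge1$. With $X=e^x$ and $x=-n_1\log t_1-n_2\log t_2$, we have
$$dx=\frac{dt_1\,dt_2}{t_1t_2},\qquad X^w=t_1^{-w\cdot n_1}t_2^{-w\cdot n_2},\qquad h=X^v\tilde h,$$
where $\tilde h$ is a polynomial in $t_1,t_2$ with nonnegative coefficients and $\tilde h(0)>0$. For a Laurent polynomial $P$, the function $Ph^\sigma$ is thus $X^{\sigma v}$ times a Laurent series in $t_1,t_2$. We write $\CT$ for its constant term at the corner, which is zero unless $\sigma v\in\Z^2$. Let $N$ be a common multiple of all the $a_i$, and put $\kappa=\sum_{\rm corners}1/(a_1a_2)$.

\begin{enumerate}
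\item Let $\psi$ be smooth, equal to $0$ below $m+1$ and to $1$ above $m+2$. For large $\operatorname{Re}s$, consider the Mellin transform
$$\mathcal M(s)=\int\psi(E)W_P'(E)E^{-s}\,dE=\int_{\R^2}\psi(h)Ph^{-s}\,dx .$$
The charts $(t_1,t_2)\in[0,\infty)^2$ glue to a compact surface with corners, on which we take a fine partition of unity. In the interior, $h$ has no critical point where $h>m$, so it can serve as a coordinate. Near a boundary point, multiplying one of the $t_i$ by a positive function gives coordinates in which $h=t_1^{-a_1}t_2^{-a_2}$ at a corner, and $h=t_i^{-a_i}$ on an edge. Each piece of $\mathcal M$ is therefore the integral of a monomial, with exponents affine in $s$, against a fixed smooth function of compact support.

Repeated integration by parts shows that $\mathcal M$ is meromorphic and decays faster than any power of $|\operatorname{Im}s|$ in vertical strips. Its poles lie in $\frac1N\Z$ and have order at most two, and only the corners produce double poles. Expanding $\tilde h^{-s}$ in the original coordinates, we find that the coefficient of $(s-s_0)^{-2}$ is
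$$c_P(s_0)=\sum_{\rm corners}\frac{\CT\,Ph^{-s_0}}{a_1a_2}.$$

\item Mellin inversion and a shift of the contour give
$$W_P'(E)\sim\log E\sum_{s_0}c_P(s_0)E^{s_0-1}+\big(\text{a series in }\C((E^{-1/N}))\big).$$
The rapid decay of $\mathcal M$ allows termwise differentiation.

\item By \eqref{VW} and \eqref{S},
$$S_j'(m-E)=\frac{i^j}{\pi j!}\sum_r\frac{(-1)^r}{r!}W^{(r+1)}_{P_{j,r}}(E).$$
Put $\sigma=r-s_0$, so that $(-1)^r(s_0-1)\cdots(s_0-r)/r!=\binom\sigma r$. We obtain the expansion in part (1) of the proposition, with the formal series
\begin{equation}\label{frac}
\cZ_\sigma(g)=\sum_{\rm corners}\frac{\CT\,H^{[\sigma]}}{a_1a_2},\qquad H^{[\sigma]}=\sum_{j\ge0}\frac{g^j}{j!}\sum_r\binom\sigma rP_{j,r}h^{\sigma-r}.
\end{equation}
At each corner, $P_{j,r}h^{-r}$ is a power series in $t_1,t_2$, so $\cZ_\sigma=0$ for $\sigma<0$. The series $\cZ_\sigma$ is even because $S_j=0$ for odd $j$. For integers $n\ge0$, \eqref{moments} gives $\cZ_n(g)=\kappa Z_n(e^g)$, which is part (2).
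\end{enumerate}

\subsection{Proof of Proposition~\ref{infty}: fractional powers}

It remains to show that each $\cZ_\sigma$ is the Taylor series of a real-analytic function on $\R$ that satisfies part (3). Consider the associative product
$$X^w\star X^{w'}=e^{g\,w\wedge w'/2}X^{w+w'}.$$
In each order of $g$ it is a bidifferential operator in $x$. Let $H=\sum_se^{gc_s}X^{v_s}$. By \eqref{moments}, $H^{[n]}=H^{\star n}$ for integers $n\ge0$. It follows that
$$H^{[\sigma]}\star H^{[\sigma']}=H^{[\sigma+\sigma']}$$
for all $\sigma,\sigma'$. Indeed, each coefficient in $g$, divided by $h^{\sigma+\sigma'}$, is a polynomial identity in $\sigma,\sigma'$ that holds for nonnegative integers.

Fix a corner, and write its vertex as $v=dv_0$ with $d$ a positive integer and $v_0$ primitive. Only those $\sigma$ with $d\sigma\in\Z$ contribute at this corner. Let $\mu$ range over the integer vectors with $\mu\cdot n_1\le0$ and $\mu\cdot n_2\le0$, and put $|\mu|=-\mu\cdot(n_1+n_2)$. Write
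$$H=\sum_\mu H_\mu X^{v+\mu},\qquad J=H^{[1/d]}=\sum_\mu J_\mu X^{v_0+\mu}.$$
The equation $J^{\star d}=H$ gives $J_0=H_0^{1/d}$, where $H_0=\sum_{v_s=v}e^{gc_s}$ is positive on $\R$. For $\mu\ne0$ it gives
\begin{equation}\label{root}
J_0^{d-1}J_\mu\sum_{i=1}^de^{g(2i-d-1)\,v_0\wedge\mu/2}=H_\mu-\sum e^{g\alpha}J_{\mu_1}\cdots J_{\mu_d}.
\end{equation}
The last sum runs over $\mu_1+\cdots+\mu_d=\mu$ with at least two nonzero parts, and
$$\alpha=\tfrac12\sum_{i<i'}(v_0+\mu_i)\wedge(v_0+\mu_{i'}).$$
The sum on the left of \eqref{root} is at least $1$ for real $g$. By induction on $|\mu|$, each $J_\mu$ is therefore the Taylor series of a real-analytic function on $\R$ that is algebraic over $\R(e^g)$.

Any such function $a$ has a growth rate $\Lambda(a)=\lim_{g\to+\infty}g^{-1}\log|a(g)|\in[-\infty,\infty)$, by Puiseux's theorem. In a term of the last sum in \eqref{root}, put $\Sigma=\sum_{i<i'}|\mu_i||\mu_{i'}|$. Then $\Sigma\ge|\mu|/2$. So $\alpha$ and all the powers of $J_0$ together contribute at most $C_0\Sigma$ to the growth rate of $J_\mu$, for a constant $C_0$. Only finitely many $H_\mu$ are nonzero, and $\sum|\mu_i|^2+2\Sigma=|\mu|^2$. By induction we get $\Lambda(J_\mu)\le C|\mu|^2$ for all $\mu\ne0$, provided $C$ is large.

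Finally, let $n=d\sigma$. Then $\CT H^{[\sigma]}=\CT J^{\star n}$ is a finite sum of products $e^{g\alpha}J_{\mu_1}\cdots J_{\mu_n}$ with $\sum\mu_i=-nv_0$. In these products $\sum|\mu_i|=O(n)$ and $\alpha=O(n^2)$. Hence this sum is real-analytic on $\R$ and algebraic over $\R(e^g)$, and its growth rate is at most a constant times $n^2$. Summing over the corners in \eqref{frac} completes the proof.\qed

\end{document}
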